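# Order-invariant first-order logic collapses on classes of bounded expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that order-invariant first-order logic has the same expressive power as first-order logic on every class of finite structures of bounded expansion. This settles the cases of bounded degree, bounded treewidth, planar graphs and all proper minor-closed classes. The collapse fails on a nowhere dense class. We also show that order-invariant first-order logic is not Hanf local.

## 1. Introduction

A first-order (FO) sentence with an extra symbol $<$ is *order-invariant on* a class $\mathcal C$ of finite structures if, in each member of $\mathcal C$, it has the same truth value for all linear orders. Gurevich showed that such sentences can define properties that FO cannot (see [16, §5.2]). Benedikt and Segoufin [3] asked what happens on tame classes.

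**Previous results.** Order-invariant FO was known to collapse to FO on words and trees [3], on hollow trees [12], and on classes of bounded treedepth [6] or shrub-depth [1]. On graphs of bounded degree or treewidth [3], and on planar graphs [7], it was known to be contained in monadic second-order logic.

For bounded degree, the collapse was known for several fragments:

- successor-invariant FO [10];
- two-variable logic, also with counting [11, 2];
- cluster first-order logic [9];
- local-order-invariant FO [1, 17].

Grange [11] conjectured the full collapse for bounded degree. It was still listed as open in November 2026 [1].

On arbitrary finite structures, Grohe and Schwentick [14] proved that order-invariant FO is Gaifman local. Whether it is Hanf local has, to my knowledge, remained open.

**New results.** Write $A\equiv_k B$ if $A$ and $B$ satisfy the same sentences of quantifier rank at most $k$.

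**Theorem 1.** *Let $\mathcal C$ be a class of finite relational structures of bounded expansion. For every $k$ there is $f$ such that any $A,B\in\mathcal C$ with $A\equiv_f B$ have linear orders with $(A,<_A)\equiv_k(B,<_B)$.*

The relation $\equiv_f$ has finitely many classes, each FO-definable. Together with linear-time FO model checking [5], this gives:

**Corollary 2.** *If $\mathcal C$ has bounded expansion, every sentence that is order-invariant on $\mathcal C$ is equivalent on $\mathcal C$ to an FO sentence. In particular, each such sentence can be evaluated on $\mathcal C$ in linear time.*

A sentence is *Hanf local* if, for some $r$, it never distinguishes two structures related by a bijection that preserves isomorphism types of $r$-neighbourhoods.

**Theorem 3.** *There are sentences $\varphi_a,\varphi_b$, order-invariant on all finite structures, such that:*

*(a) on some class of locally bounded treewidth (hence nowhere dense), $\varphi_a$ is equivalent to no FO sentence;*

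*(b) $\varphi_b$ is not Hanf local.*

**Method.** Section 3 shows that colourings, orientations and choice functions can be added to two similar sparse structures so that they stay similar. It adapts the idea of generic expansions (cf. [4]) to finite structures.

Sections 4 and 5 construct the orders. We cover the structure by windows, each a disjoint union of simpler blocks, in the spirit of [13]. We place a few blocks at both ends of the order so that their type absorbs whatever lies between them. Separating rare from frequent types, and exhibiting all frequent behaviour at the ends of the order, are ideas of Grange [10, 11].

The proof uses compactness and gives no explicit bound on $f$.

## 2. Preliminaries

Signatures are finite unless stated otherwise. Unary functions are identified with their graphs. Adjacency and distance refer to the Gaifman graph $G$, and $N[v]$ is the closed neighbourhood of $v$. We sometimes treat a tuple as the set of its entries.

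For a linear order $\prec$, let $\mathrm{WR}_r[v]$ be the set of $u$ such that some path of length at most $r$ from $v$ to $u$ has $u$ as its least vertex.

**Fact A** [15]. *A class has bounded expansion if and only if there is a function $w$ such that each member has a single order $\prec$ with $|\mathrm{WR}_r[v]|\le w(r)$ for all $r$ and $v$.*

**Fact B** [18, §6]. *Take a class of bounded expansion whose signature includes unary functions, and finitely many terms in one variable. Adding all edges $\{g(x),g'(x)\}$, for $g,g'$ among these terms, preserves bounded expansion.*

This is the stability of bounded expansion under transitive fraternal augmentation, iterated.

**Fact C.** *For each formula $\varphi(\bar y,\bar z)$ there is $r$, and then for each $s$ there is $q$, such that the following holds in every structure. Let $|S|\le s$. Let $\bar a,\bar a'$ avoid $S$, and let $(S,\bar a)$ and $(S,\bar a')$ have the same rank-$q$ type. If both $\bar a$ and $\bar a'$ are at distance greater than $r$ in $G-S$ from $\bar c\setminus S$, then $\varphi(\bar a,\bar c)\leftrightarrow\varphi(\bar a',\bar c)$.*

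To see this, delete $S$ and record its incidences by new relations. This does not increase quantifier rank. Then apply Gaifman's theorem [8] and the composition of types under disjoint union.

## 3. Decorations

Let $\sigma$ be a relational signature containing a binary symbol $R$, and let $D$ be an integer. A *state* of an element $v$ consists of a colour $\chi(v)\in\{0,\dots,D\}$ and pointers $p_0(v),\dots,p_D(v)\in N[v]$. We require $R(v,p_0(v))$ whenever $R(v,u)$ holds for some $u$.

States of two adjacent elements are *compatible* if their colours differ and one element points to the other. A *decoration* gives every element a state, compatibly along all edges. If at most $D$ neighbours of $v$ have states, then $v$ has a state compatible with all of them.

**Proposition 4.** *Let $\mathcal C$ have bounded expansion. There is $D$ such that for every $k$ there is $f$ with this property: any $A,B\in\mathcal C$ with $A\equiv_f B$ have $\equiv_k$-equivalent decorations.*

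We will arrange that every suitable finite pattern that could occur in many independent places does occur. Patterns are organised in levels, so that higher levels never obstruct lower ones.

Let $T$ be the FO theory of $\mathcal C$. Take $w$ and $\prec$ from Fact A, and put $d=5w(1)$ and $D=6w(1)$. Enumerate all $\sigma$-formulas, allowing dummy free variables, as $\varphi_1,\varphi_2,\dots$.

### 3.1 Demands

Put $\ell_0=1$. For $j=1,2,\dots$ define the following parameters of *level* $j$, in this order:

- $\rho_j=2\ell_{j-1}$.
- $r_j\ge2\rho_j$ is such that $r_j/2$ works in Fact C for $\varphi_1,\dots,\varphi_j$, however their variables are split.
- $s_j=w((j+1)r_j+2)$.
- $t_j=(j+s_j)r_j+j(D+1+s_1+\dots+s_{j-1})$, and $\ell_j=t_j+2\rho_j$.
- $q_j$ works in Fact C for these formulas and $s_j$, and suffices to express (T1)–(T3) below.
- $m_j$ and $n_j$ are thresholds, fixed in §3.2 and §3.3 respectively.

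Level $j$ has its own *back pointers* $b_{j,1},\dots,b_{j,s_j}$, with values in $N[v]$. The *data below level $j$* of an element are its state and its back pointers of levels less than $j$.

A *template* $\tau$ of level $j$ consists of the following, subject to (T1)–(T3).

- A complete rank-$q_j$ $\sigma$-type $\theta(\bar x,\bar y)$ with $0\le|\bar x|\le s_j$ and $|\bar y|\le t_j$. It says that all entries are distinct, that $\bar y$ is connected, and that each entry of $\bar x$ has a neighbour in $\bar y$.
- A nonempty subtuple of $\bar y$, called the *core*.
- A *prescription* of colours for $\bar x$, and of data below level $j$ for the core, with all pointer values among $\bar x\bar y$.

We extend the prescription to the level-$j$ back pointers on all of $\bar y$. The pointer $b_{j,a}$ makes one step along a shortest path to $x_a$ inside $\bar y\cup\{x_a\}$. For $a>|\bar x|$ it is the identity. Each level has finitely many templates.

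If $\theta(S,Q)$ holds, $Q$ is an *option* for $(\tau,S)$, with *base* $S$. In an expansion, $Q$ is *realised* if it carries the prescribed values.

The *halo* of $Q$ consists of $Q$ and all elements within distance $\rho_j$ of its core in $G-S$. Any element of the halo is joined to any element of $S$ by a path of length at most $\ell_j$ through the halo.

Options for $(\tau,S)$ are *separated* if they are pairwise disjoint and their cores are at pairwise distance greater than $r_j$ in $G-S$. An element lies in at most two halos of a separated family.

A *demand* of level $j$ is a pair $(\tau,S)$ that has $n_j$ separated options. In an expansion, it is *active* if $S$ has the prescribed colours. It is *satisfied* if it is inactive or has $j$ separated realised options.

The type $\theta$ must imply the following for every option, with base $S$ and core $C$.

**(T1)** Prescribed pointers go to closed neighbourhoods. The prescribed states are legal states, compatible within $C$. An element of $C$ adjacent to an element of $S$ points to it and has a different colour.

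**(T2)** Every element outside $C\cup S$ has at most $d$ neighbours in $C$.

**(T3)** Let $(\tau',S')$ be a demand of level $i<j$ with $S'\not\subseteq S$. Suppose it has $m_i$ separated options whose halos meet $C$ and avoid $S$. Then $S'\subseteq C\cup S$, and the prescription already satisfies this demand. That is, either it makes the demand inactive, or it realises $i$ separated options contained in $C$.

For a given prescription, these conditions are $\sigma$-formulas whose rank is bounded in terms of the lower levels. So the definition is not circular.

Let $\Phi_j$ say that the states form a decoration, that back pointers of level at most $j$ go to closed neighbourhoods, and that all demands of level at most $j$ are satisfied.

### 3.2 Closed sets

Work in a member of $\mathcal C$, at level $i$. Call an option *late* if its whole halo comes after its whole base in $\prec$. If an option is not late, the least element of its halo lies in $\mathrm{WR}_{\ell_i}[\max S]$. Hence all but $2w(\ell_i)$ options of a separated family are late. Also, if $x$ is in the halo of a late option, then $S\subseteq\mathrm{WR}_{\ell_i}[x]$.

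Say that a set $P$ *crowds* $(\tau,S)$ if it meets the halos of $m_i$ separated options. In that case at least $m_i/2-w(\ell_i)$ elements $x\in P$ satisfy $S\subseteq\mathrm{WR}_{\ell_i}[x]$. For a given $x$, the number of such pairs $(\tau,S)$ is bounded independently of $m_i$. We can therefore fix $m_i$ so that every $P$ crowds at most
$$\frac{2^{-i-2}|P|}{s_i+i\,t_i}$$
pairs of level $i$.

Similarly, an element with more than $d$ neighbours in $P$ belongs to $\mathrm{WR}_1[x]$ for at least $4w(1)$ elements $x\in P$. So there are at most $|P|/4$ such elements.

For each finite value of $|P|$ these bounds are first-order. They therefore hold in all models of $T$.

Consider a model of $T+\Phi_J$, with the demands of level at most $J$, or a model of $T$ and all $\Phi_j$, with all demands. Call a finite set $P$ *closed* if it contains:

- every element with more than $d$ neighbours in $P$;
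- the base of every demand that it crowds;
- $i$ separated realised options for every active level-$i$ demand that it crowds.

**Claim 1.** *Every finite $P_0$ lies in a closed set of size at most $2|P_0|$.*

*Proof.* Fix witnessing options for every active demand. Let $F(P)$ be the set of elements required by the three clauses. Then $F$ is monotone and $|F(P)|\le|P|/2$. The iteration $P\mapsto P_0\cup F(P)$, started at $P_0$, is increasing and never exceeds size $2|P_0|$. ∎

### 3.3 Satisfying all demands

Fix $J$. A *seed* is a set $C$ with data below level $J+1$ that satisfies (T1)–(T3) with $S=\emptyset$. Here (T3) is required for all demands of level at most $J$, including those with empty base. The empty set is a seed. So is any closed set in a model of $T+\Phi_J$.

**Claim 2.** *For suitable thresholds $n_i$, independent of $J$, every seed in a member of $\mathcal C$ extends to an expansion satisfying $\Phi_J$.*

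*Proof.* We assign values and never change them. We maintain a set of *pieces*. Initially the only piece is the seed, which has level $J+1$ and is its own core.

An initial stage treats the demands with empty base. Then there is one stage for each element $v$, in increasing order. It gives $v$ a state if $v$ has none, and then treats the demands with $\max S=v$. Each stage treats its demands by increasing level, up to $J$.

Call a level-$i$ option *free* if its halo meets no piece of level at most $i$ and no core of a piece of higher level. To treat an active level-$i$ demand that is not yet satisfied, choose $i$ separated, late, free options. Give them their prescribed values and declare each a piece. At the end, set all unassigned back pointers to the identity.

Lateness and freeness ensure that no value is overwritten. They also ensure that a new core has no previously decorated neighbour outside $S$. By (T1), states remain compatible. Moreover:

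$(*)$ When a level-$i$ piece with base $S$ is created, no other core is within distance $\rho_i$ of its core in $G-S$.

It remains to show that the required choices exist.

*Choosing a state.* Suppose $v$ has no state at the start of its stage. All bases used so far precede $v$. By $(*)$, $v$ is adjacent to at most one core. By (T2) it has at most $d$ neighbours there. It has at most $w(1)$ earlier neighbours. So at most $D$ neighbours have states, and a compatible state exists.

*Choosing options.* Take $n_i$ separated options for the current demand, and discard the at most $2w(\ell_i)$ that are not late. If $S\ne\emptyset$, let $v=\max S$.

Suppose a piece of level at most $i$ meets a remaining halo. That piece is late and was created no later than the current stage. So its base is empty or contained in $\mathrm{WR}_{2\ell_i}[v]$. The total size of all such pieces is therefore at most a constant $c_i$, depending only on $w$ and the templates of levels at most $i$. They spoil at most $2c_i$ options.

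At most one core of level greater than $i$ meets the remaining halos. In the initial stage, only the seed has such a level. In stage $v$, two such cores would be joined by a walk of length at most $2\ell_i$ through elements $\succeq v$. Both pieces predate this stage, so the walk avoids their bases. This contradicts $(*)$ for the piece created last.

Suppose this one core meets $m_i$ of the halos. Then (T3) applies to it, because it is either the seed or has a base that precedes $v$ and these halos. So the demand is inactive or already satisfied, contrary to assumption.

Thus $n_i=2w(\ell_i)+2c_i+m_i+i$ suffices. ∎

### 3.4 Model completeness

Let $T^*=T\cup\{\Phi_j:j\ge1\}$, a theory in a countable signature. A *fact* is a formula $\chi(u)=c$ or $g(u)=u'$, where $g$ is a pointer or back pointer. A *basic* formula is an existentially quantified conjunction of a $\sigma$-formula and finitely many facts.

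**Claim 3.** *Modulo $T^*$, every formula is equivalent to a finite disjunction of basic formulas.*

*Proof.* Treat all $\sigma$-formulas as atomic. Existential formulas are then equivalent to disjunctions of basic ones, so we can use Robinson's test. Let $M_0\subseteq M$ be models of $T^*$ whose $\sigma$-reducts form an elementary extension. We must show that a basic formula over $M_0$ that holds in $M$ also holds in $M_0$. Note that $M_0$ is closed under all pointers.

Put the parameters and witnesses in a finite closed set $P\subseteq M$. View the $\sigma$-part of the formula as a formula $\varphi$ about the tuple $P$. Choose $j>|P|$ so that $\varphi$ is among $\varphi_1,\dots,\varphi_j$ and all back pointers mentioned have level less than $j$.

Link two elements of $P\setminus M_0$ if a path of length at most $r_j$ outside $M_0$ joins them. Let $C$ be a component of this link relation. Let $S$ consist of the elements of $M_0$ reachable from $C$ by a path of length at most $r_j$ whose other vertices are outside $M_0$. Then:

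$(\dagger)$ The $r_j$-ball around $C$ in $G-S$ avoids $M_0$ and meets $P$ only in $C$.

*We have $|S|\le s_j$.* Take a finite nonempty $S_0\subseteq S$. The linking paths and the paths towards $S_0$ give a finite connected set outside $M_0$. It has diameter at most $(j+1)r_j$ and is adjacent to every element of $S_0$. By elementarity there are arbitrarily many disjoint such sets of the same size.

The same configurations therefore occur in members of $\mathcal C$. There, put $v=\max S_0$ and $\lambda=(j+1)r_j+2$. At most $w(\lambda)$ of the sets contain an element before $v$. Any other set witnesses $S_0\subseteq\mathrm{WR}_\lambda[v]$. Hence $|S_0|\le w(\lambda)=s_j$.

Let $Q$ consist of $C$, the linking paths, paths towards all of $S$, and the values on $C$ of the pointers below level $j$, omitting the elements of $S$. Then $Q$ is connected, avoids $M_0$, and has at most $t_j$ elements. Define $\tau$ by the type of $(S,Q)$, the core $C$, the colours of $S$ and the data of $C$.

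*This is a template.* (T1) holds because elements of $M_0$ cannot point into $C$. (T2) follows from $(\dagger)$ and the closedness of $P$.

Let $(\tau',S')$ be as in (T3). It is crowded by $P$, so $S'\subseteq P$. A halo that meets $C$ and avoids $S$ joins $C$ to every element of $S'$ within distance $\ell_i\le r_j$. By $(\dagger)$, $S'\setminus S\subseteq C$. Pick $v\in S'\setminus S$.

If the demand is active, $P$ contains $i$ separated realised options. From each element of such an option, back pointers lead to $v\notin M_0$. So the option avoids $M_0$. It is also connected, adjacent to $v$ and contained in $P$. Hence it lies in $C$, proving (T3).

*Moving $C$ into $M_0$.* By $(\dagger)$, $Q$ is separated from every option for $(\tau,S)$ in $M_0$. By elementarity, $M_0$ has arbitrarily large separated families of options. So $(\tau,S)$ is an active demand in $M_0$, and it has $j$ separated realised options there.

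Each entry of our tuple outside $C\cup S$ is within distance $r_j/2$, in $G-S$, of at most one of their cores. So some core $C'$ is farther than $r_j/2$ from all these entries. By $(\dagger)$ and Fact C, replacing $C$ by $C'$ preserves $\varphi$. It also preserves the facts: those about $C$ are prescribed by $\tau$, and no other entry points into $C$.

Do this for each component in turn. Entries already moved lie in $M_0$, so $(\dagger)$ still applies. We obtain witnesses in $M_0$. ∎

### 3.5 Proof of Proposition 4

Apply Claim 3 to the finitely many sentences describing rank-$k$ types of decorated structures. By compactness, the resulting equivalences follow from $T+\Phi_J$ for some $J$, and mention only levels at most $J$.

Expand $A$ to satisfy $\Phi_J$, using Claim 2. The rank-$k$ type of its decoration is implied by a true basic sentence from a fixed finite list. By Claim 1, the witnesses lie in a closed set $P$ of bounded size.

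Consider the tuple formed by $P$ and its pointer values. A $\sigma$-sentence of bounded rank says that there is a tuple which satisfies the $\sigma$-part of the basic sentence, and on which the data copied from $P$ form a seed. If $f$ exceeds these ranks, then $B$ has such a tuple. Extend its seed by Claim 2. The resulting expansion satisfies $\Phi_J$ and the same basic sentence, so its decoration has the same rank-$k$ type. ∎

## 4. Two lemmas on ordered graphs

Fix $k$ and put $r=2^k$. From now until the end of Section 5, "type" means rank-$k$ type.

Let $\Pi$ be a finite ordered set. A *$\Pi$-graph* is a finite, possibly empty, vertex-labelled graph with a linear order and a nondecreasing map $\pi$ to $\Pi$. The fibres of $\pi$ are called *cells* and are named by unary predicates.

**Lemma 5 (windows).** *Let $X,X'$ be $\Pi$-graphs, and let $\delta_c:\Pi\to\{0,\dots,r+1\}$ be finitely many functions, viewed as functions on vertices. Suppose that in both graphs each $\delta_c$ changes by at most $1$ along edges, and every vertex has $\delta_c=r+1$ for some $c$. If for every $c$ the two substructures induced on $\{\delta_c>0\}$ have the same type, then $X\equiv_kX'$.*

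*Proof.* Use the pseudometric $\max_c|\delta_c(x)-\delta_c(y)|$, which depends only on cells. Duplicator divides the played pairs into groups. Each group has an index $c$ and its own play of the winning strategy on $\{\delta_c>0\}$. In particular, paired vertices lie in the same cell.

In round $i$, if Spoiler's vertex is within $2^{k-i}$ of a played vertex, it joins that vertex's group. Otherwise it starts a new group, with an index $c$ for which it has $\delta_c=r+1$. Every vertex is within less than $2^k$ of the first vertex of its group. So it has $\delta_c>0$, and the strategy applies.

By induction, distinct groups are more than $2^{k-i}$ apart after round $i$. At the end, vertices of distinct groups are therefore nonadjacent and lie in different cells, which determine their order. Duplicator wins. ∎

Note that the rank needed on the windows is $k$ itself, however large $\Pi$ is.

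A *shuffle* of $\Pi$-graphs $X_1,\dots,X_m$ is their disjoint union, ordered as a $\Pi$-graph so that each $X_i$ keeps its order and meets each cell in an interval. Its *pattern* consists of the types of the $X_i$ and, for each cell, an order on the indices. Playing componentwise shows that the pattern determines the type of the shuffle. Write $XY$ for the shuffle that puts $X$ before $Y$ in every cell.

**Lemma 6 (absorption).** *For every set $\Theta$ of types of $\Pi$-graphs there is a pattern $e_\Theta$, with component types in $\Theta$, such that $e_\Theta Xe_\Theta\equiv_k e_\Theta$ for every shuffle $X$ with component types in $\Theta$.*

*Proof.* The types of these shuffles form a finite monoid $M$. For $m\ge2^k$ we have $X^m\equiv_kX^{m+1}$: play the game for linear orders on the indices, and the identity inside the copies. So $M$ is aperiodic. For an idempotent $e$ in the minimal ideal of a finite monoid, $eMe$ is a group. Here that group is trivial. Take any pattern of type $e$. ∎

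## 5. Proof of Theorem 1

### 5.1 Matched sequences

We may assume that the structures are vertex-labelled graphs. To arrange this, add a vertex for each tuple of each relation. Join it to each entry through a new vertex labelled by the position. Ordering the original elements first shows that bounded expansion is preserved. Similar structures give similar graphs, and $\equiv_{k+2}$-equivalent orders on the graphs restrict to $\equiv_k$-equivalent orders on the structures.

Also add one marked isolated vertex, and the constant function with that value. This too preserves bounded expansion. In this section $G$ denotes the labelled graph without any auxiliary symbols.

Suppose the theorem fails for $k$. Then there are pairs $A_n\equiv_nB_n$ with no $\equiv_k$-equivalent orders. Call a sequence of pairs *matched* if its structures form a class of bounded expansion, and each sentence has the same value in $A_n$ and $B_n$ for all large $n$.

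We will expand our sequence finitely many times, keeping it matched. *Definable* means definable by one parameter-free formula in all the current structures. By passing to a subsequence, we may assume that any given sentence holds in all of them or in none. We do this tacitly, in particular for inclusions between definable relations.

Two kinds of expansion keep the sequence matched.

1. We may add definable unary predicates. By Fact B, we may also add definable functions and binary relations whose pairs have the form $(g(x),g'(x))$, for finitely many terms $g,g'$.
2. We may add a decoration. By Proposition 4, it suffices to choose for each $n$ decorations equivalent to the largest possible rank up to $n$.

These give two tools.

**Choice.** *Given a term $g$ and a definable set $X$, we can mark exactly one element of $X$ in each fibre of $g$ that meets $X$.* Add $R=\{(g(x),x):x\in X\}$, decorate, and use $p_0$.

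**Nesting.** *Given finitely many terms, we can obtain a definable finite partition on each part of which their kernels form a chain. The part of $x$ depends only on the values of the terms at $x$.* Add the edges $\{g(x),g'(x)\}$ and decorate. Then record which equations $g(x)=g'(x)$ and $p_i(g(x))=g'(x)$ hold.

### 5.2 Windows and blocks

Decorate, and let $\to_0$ consist of the pointers and all loops. Given $\to_i$, make any two out-neighbours of a vertex adjacent and decorate again. Let $\to_{i+1}$ consist of the new pointers and all compositions of two $\to_i$-arcs. Each $\to_i$ is given by finitely many terms.

Every path $x_0\dots x_m$ of $G$ contains a common $\to_{2m}$-out-neighbour of its ends. For the induction step, let $u$ work for $x_0\dots x_{m-1}$. If $x_m\to_0x_{m-1}$, compose the arcs. Otherwise $x_{m-1}\to_0x_m$, so $u$ and $x_m$ are joined by a $\to_{2m-1}$-arc. The head of that arc works.

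Let $\mathrm{Out}(x)$ be the $\to_{2r+3}$-out-neighbourhood of $x$. Then:

$(\ddagger)$ If $G[X]$ is connected of radius at most $r$, some $u\in X$ belongs to $\mathrm{Out}(x)$ for all $x\in X$.

Indeed, let $U$ be the set of $\to_{2r}$-out-neighbours of the centre that lie in $X$. Every $x\in X$ has a $\to_{2r}$-arc into $U$. On $U$, the relation $\to_{2r+1}$ contains a tournament. So some $u\in U$ is reachable from all of $U$ in at most two steps, and this $u$ works.

Decorate once more, after adding the necessary edges, to get a colouring $\chi$ that is injective on $\mathrm{Out}(x)\cup\mathrm{Out}(y)$ whenever $x,y$ are equal or adjacent in $G$.

The *window* $W_c$ is the set of $x$ for which $\mathrm{Out}(x)$ contains a vertex of colour $c$. Call that vertex $f_c(x)$, and put $f_c(x)=x$ outside $W_c$.

For a set $I$ of colours, let $Y_I=\bigcap_{c\in I}W_c$. On $Y_I$, let $E_I$ be the equivalence relation "$f_c(x)=f_c(y)$ for all $c\in I$". Its classes are the *$I$-blocks*. The only $\emptyset$-block is the whole graph. For an $I$-block $K$, let $K^\circ=\{x\in K:\chi(x)\notin I\}$. We have:

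- **(W1)** $G$ has no edges between distinct $I$-blocks.
- **(W2)** For $c\in I$, the only possible vertex of colour $c$ in $K$ is the common value of $f_c$ on $K$.
- **(W3)** Every $r$-ball of $G[K^\circ]$ lies in some $W_c$ with $c\notin I$.

The first two follow from the choice of $\chi$, and the third from $(\ddagger)$.

For $x\in K^\circ$ and $c\notin I$, let $\delta_{I,c}(x)$ be the distance in $G[K^\circ]$ from $x$ to $K^\circ\setminus W_c$, truncated at $r+1$.

### 5.3 Zones and chains

Choose a definable finite partition $Z_0$ on each part of which the kernels of the $f_c$ form a chain. Refine it so that the part of $x$ also determines:

- the label of $x$, its colour, and the windows containing it;
- all the values $\delta_{I,c}(x)$;
- for each $c$, whether $x$ is adjacent in $G$ to $f_c(x)$.

For $z\in Z_0$, let $\mathcal E_0(z)$ be the chain of equivalence relations on $z$ consisting of the universal relation, equality, and the kernels of the $f_c$ with $z\subseteq W_c$. It contains $E_I|_z$ whenever $z\subseteq Y_I$.

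A *task* is a pair $(I,c)$ with $c\notin I$. List the tasks in order of nonincreasing $|I|$. For the $i$-th task, with $I'=I\cup\{c\}$, we construct:

- a definable finite partition of $Y_{I'}$ into *regions*, each a union of $I'$-blocks;
- on each region $\Lambda$, a chain $E_I|_\Lambda=\Gamma_0\supseteq\dots\supseteq\Gamma_m=E_{I'}|_\Lambda$ of kernels of terms;
- the refinement $Z_i$ of $Z_{i-1}$ by the regions;
- for each $z\in Z_i$, a finite chain $\mathcal E_i(z)$ of kernels of terms that contains the restriction of the previous chain.

They will satisfy:

**(P)** If $z\subseteq\Lambda$, the members of $\mathcal E_i(z)$ between $E_I|_z$ and $E_{I'}|_z$, inclusive, are exactly the relations $\Gamma_a|_z$.

*Construction.* Consider each $z\in Z_{i-1}$ inside $Y_{I'}$, and each member $\ker g$ of $\mathcal E_{i-1}(z)$ that contains $E_{I'}|_z$. For some $e\in I'$ we have $E_{I'}|_z=\ker f_e|_z$. So we can add a function $\hat g$ with $\hat g(f_e(x))=g(x)$ for $x\in z$, equal to the identity elsewhere. The term $\hat g\circ f_e$ agrees with $g$ on $z$ and is constant on every $I'$-block.

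Apply Nesting to all these terms, the $f_e$ for $e\in I'$, and the constant function. Intersect the parts with $Y_{I'}$ to get the regions. On a region, let the $\Gamma_a$ be those kernels of these terms that are contained in $E_I$. Add their restrictions to the old chains.

Every old relation now either lies below $E_{I'}$, or lies above $E_I$, or restricts some $\Gamma_a$. So we obtain chains, and (P) holds.

The parts of the last partition are the *zones*. Restrict every chain $\mathcal E_i$ to the zones, identifying equal relations. Property (P) survives this restriction. Fix a linear order on the set of zones.

### 5.4 Schemes

A *scheme* at stage $i$ gives, for each zone $z$ and each $E\in\mathcal E_i(z)$, a definable function $\lambda_E$ from $z$ to a finite ordered set. Define
$$x\,E^*\,y\iff x\,E\,y\ \text{ and }\ \lambda_F(x)=\lambda_F(y)\text{ for all }F\in\mathcal E_i(z)\text{ with }F\supsetneq E.$$

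A linear order *obeys* the scheme if:

- the zones are intervals, in their fixed order;
- every $E^*$-class is an interval on which $\lambda_E$ is nondecreasing.

Obeying orders exist: go down each chain, alternately sorting by $\lambda_E$ and grouping by the next relation.

We start at stage $0$ with all $\lambda_E$ constant. We use only two modifications.

**(M1)** Pass to the next stage, giving each new relation a constant $\lambda$.

**(M2)** For consecutive members $E\supsetneq F$ of a chain, replace $\lambda_E$ by the lexicographically ordered pair $(\lambda_E,\lambda')$. Here $\lambda'$ is definable, has finitely many values, and is constant on $F^*$-classes.

Neither modification changes an existing starred relation, and neither enlarges the set of obeying orders. In particular, $(E_I|_z)^*=E_I|_z$ throughout.

Let $\pi$ be a definable map with finite range. A family of classes of a definable equivalence relation is *decided for $\pi$* if there is a definable function that assigns to each element the type of $(G[K],<,\pi)$, where $K$ is its class. This one function must be correct in all the structures and for all obeying orders. If we do not mention $\pi$, it is the map to zones. A decided family stays decided under further expansions and modifications.

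### 5.5 Deciding all blocks

We perform the tasks in order, and show by descending induction on $|I|$ that the $I$-blocks become decided.

Consider the $i$-th task $(I,c)$. The $I'$-blocks are already decided. Apply (M1), and treat each region $\Lambda$ in turn. For $x$ in a zone $z\subseteq\Lambda$, put
$$\pi_a(x)=\bigl(z,\ (\lambda_F(x))_{F\in\mathcal E_i(z),\ F\supsetneq\Gamma_a|_z}\bigr).$$
Order these values lexicographically, with coarser relations first. We decide the $\Gamma_a$-classes for $\pi_a$, for $a=m,m-1,\dots,0$.

The $\Gamma_m$-classes are $I'$-blocks. Since $(E_{I'}|_z)^*=E_{I'}|_z$, the map $\pi_m$ is constant on the intersection of a block with a zone. Its value there is definable. So these classes are decided for $\pi_m$.

Now suppose the $\Gamma_{a+1}$-classes are decided for $\pi=\pi_{a+1}$. Let $K$ be a $\Gamma_a$-class, and call the $\Gamma_{a+1}$-classes inside it its *children*.

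In every obeying order, $(G[K],<,\pi)$ is a shuffle of its children, for three reasons.

- By (P), every $F\supsetneq\Gamma_{a+1}|_z$ in the chain contains $\Gamma_a|_z$. So $\pi$ is nondecreasing on $K$.
- A nonempty intersection of a child with a cell is a $(\Gamma_{a+1}|_z)^*$-class, hence an interval.
- By (W1), there are no edges between children.

Let $h$ bound the number of components of the patterns $e_\Theta$ from Lemma 6. Using Choice repeatedly, select and number $2h$ children of each type in every $K$, or all of them if there are fewer. Let $\Theta$ be the set of types that occur more than $2h$ times among the children of $K$. In every cell, require the following arrangement:

1. the children with types outside $\Theta$, sorted by type and then by number;
2. selected children forming the pattern $e_\Theta$;
3. all children not used in items 1, 2 and 4, in any order;
4. further selected children forming a second copy of $e_\Theta$.

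This requirement is expressed by a definable function $\lambda'$ with finite range, constant on the intersection of each child with each cell. If $\Gamma_a|_z\ne\Gamma_{a+1}|_z$, these two relations are consecutive by (P), and we impose the requirement by (M2). If they are equal, at most one child meets $K\cap z$, so there is nothing to impose.

In every obeying order, $K$ now has the form $Ue_\Theta Xe_\Theta$, where $U$ comes from item 1. By Lemma 6 its type is that of $Ue_\Theta$. This depends only on the numbers of children of each type, truncated at $2h+1$, and these numbers are definable.

The modification leaves $\pi_0,\dots,\pi_a$ unchanged, and $\pi_a$ is a function of $\pi$. So the $\Gamma_a$-classes are decided for $\pi_a$.

When all regions have been treated, let $K$ be an $I$-block. Then $K\cap W_c$ is the union of the sets $K\cap\Lambda$, each empty or a $\Gamma_0$-class. There are no edges between these sets, and they occupy different zones. So their types determine the type of $K\cap W_c$. This completes the task.

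After all tasks $(I,c)$, we know the types of all the sets $K^\circ\cap W_c$, by restricting to the appropriate zones. By (W3) and Lemma 5, applied to the functions $\delta_{I,c}$, these determine the type of $K^\circ$. If $I$ contains all colours, then $K^\circ$ is empty, which starts the induction.

By (W2), each vertex of $K\setminus K^\circ$ is alone in its zone within $K$, and the zones record adjacency to it. Which zones contain such vertices is definable. Hence the $I$-blocks are decided.

Finally take $I=\emptyset$. The type of the whole ordered graph, for any obeying order, is determined by finitely many sentences of the expanded signature. For large $n$, the structures $A_n$ and $B_n$ agree on these sentences. They therefore have $\equiv_k$-equivalent orders, a contradiction. ∎

## 6. Proof of Theorem 3

Both examples test whether a double cover of a cylinder is twisted. As in Gurevich's example, the order is combined with quantification over subsets. To obtain invariance on all finite structures, we first show how FO can certify any decidable promise without much changing the local geometry.

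### 6.1 Certification

For a structure $H$, let $H^g$ denote a graph obtained from its Gaifman graph by adding one path through all old vertices and some new ones. On this path, old vertices are more than $g$ steps apart.

**Lemma 7.** *Let $\mathcal H$ be a decidable isomorphism-closed class of finite structures. There is an FO sentence $\gamma$, in a larger signature with a unary predicate $O$, such that:*

1. *in every finite model of $\gamma$, the structure induced on $O$, in the original signature, belongs to $\mathcal H$;*
2. *for all $H\in\mathcal H$ and $g$, some finite model induces $H$ on $O$ and has a map to some $H^g$ that fixes $H$. This map sends adjacent elements to equal or adjacent vertices, and is at most $(2r+1)$-to-one on every $r$-ball.*

*Proof.* A nondeterministic Turing machine guesses a structure, checks membership in $\mathcal H$, and marks one tape cell per element, with arbitrary spacing. It then announces each tuple of each relation $R$. To do so, it puts tokens $1,2,\dots$ on the entries and enters a state $q_R$.

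The sentence $\gamma$ describes a computation table. *Right* and *up* are commuting partial injections, and the domain and range of each are invariant under the other. Exactly one cell, the corner, has no predecessor under either. Cells record the machine's state and obey the usual local rules. Bottom cells are blank, with a head only at the corner. Top cells record acceptance, and $O$ consists of the marked top cells.

Call a tuple *announced* if its $i$-th entry carries token $i$ and state $q_R$, for each $i$. We also require:

- each $R$-tuple lies in $O$ or is mapped by *up* to an $R$-tuple;
- each $R$-tuple is announced or is the *up*-image of an $R$-tuple;
- each cell with token $1$ and state $q_R$ starts an announced $R$-tuple.

Under *right* and *up*, the component of the corner is a rectangle holding an accepting run. Any other component with top cells has a blank bottom row and no head, so it contributes nothing to $O$.

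An $R$-tuple in $O$ can be traced down to an announcement of the run. Conversely, the $R$-tuple required by an announcement can be traced up to $O$. So its entries lie in one row of the rectangle, and it is the intended tuple. This proves (1).

For (2), take the table of a suitable run and map each cell to its tape position. ∎

### 6.2 Reading the twist

A *frame* is a finite structure with a distinguished set of *sites* $\mathbb Z_\ell\times\{1,\dots,L\}$, where $\ell\ge3$. Two relations consist of the arcs $(i,j)\to(i+1,j)$ and $(i,j)\to(i,j+1)$ respectively. The sets $\mathbb Z_\ell\times\{j\}$ are its *circles*.

Let $\alpha(u;\bar p)$ be a formula that may use $<$. A frame is *readable* if, for every linear order, there is a circle each of whose nonempty subsets is defined by $\alpha$ with some parameters. For fixed $\alpha$, readability is decidable.

A *cover* has two new elements over each site and a perfect matching over each arc. The matchings must commute over every square of the cylinder. These conditions are first-order. Going once around a circle either fixes the two sheets or swaps them, and the outcome is the same for all circles. The cover is *trivial* or *twisted* accordingly.

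For parameters $\bar p,\bar q$, consider the set that has one element over each site $u$ satisfying $\alpha(u;\bar p)$. It takes the smaller element if $\alpha(u;\bar q)$ holds, and the larger otherwise. Let $\psi$ say that for some $\bar p,\bar q$ this set is nonempty and closed under the lifted circle arcs.

For any order, $\psi$ implies that the cover is trivial. Conversely, suppose the frame is readable and the cover is trivial. Over the circle supplied by readability, one of the two sheets contains the smaller element of some fibre. That sheet witnesses $\psi$.

Apply Lemma 7 to the readable frames. Let $\varphi_\alpha$ say that the structure consists of a model of $\gamma$ and a cover of the frame on $O$, and that $\psi$ holds, with $\alpha$ evaluated in $O$. Then **$\varphi_\alpha$ is order-invariant on all finite structures.**

Given a readable frame $H$ and $g$, take the model from Lemma 7(2). Let $A_H$ be this model with the trivial cover. Let $B_H$ be the same structure, except that the sheets are swapped along the *seam*, the set of arcs $(-1,j)\to(0,j)$. The sentence $\varphi_\alpha$ distinguishes $A_H$ from $B_H$. Both structures map to $H^g$.

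We will use the fact that the cycle space of an $r$-ball is generated by cycles of length at most $2r+1$. These are the fundamental cycles of a breadth-first tree.

### 6.3 Part (a)

We use the ordering argument of Nešetřil and Rödl [19]. For all $m$ and $g$ there are $\varepsilon>0$ and arbitrarily large $m$-uniform hypergraphs of girth greater than $g$, with $N$ points and at least $N^{1+\varepsilon}$ hyperedges. Order each hyperedge at random. For large $N$,
$$N!\,(1-1/m!)^{N^{1+\varepsilon}}<1.$$
So we can arrange that every order of the points agrees with the order of some hyperedge.

Put $\ell=g$ and $m=\ell(1+2^{\ell-1})$. Name the points of each hyperedge in order, as follows. For each $i\in\mathbb Z_\ell$ in turn, there is a point $a_i$, followed by points $b_{S,i}$ for all $S\subseteq\mathbb Z_\ell$ containing $i$.

Give each hyperedge its own circle, with these circles more than $g$ apart. Join site $i$ of that circle to $a_i$. Add a hub adjacent to all its sites. For each nonempty $S$, add a vertex $w_S$ adjacent to the points $b_{S,i}$ with $i\in S$. Unary predicates distinguish the sorts.

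Let $\alpha(u;h,w)$ say that $u$ is a site adjacent to $h$, and that the point of $u$ is immediately followed by a point of $w$, among the points of $w$ and of the sites adjacent to $h$. For a correctly ordered hyperedge, its hub and $w_S$ define $S$. So the frame $H$ is readable.

If $\ell\ge2^{q+2}$, then $A_H\equiv_qB_H$. Duplicator maintains a bijection that preserves fibres, fixes everything outside the cover, and is an isomorphism except across one seam. She keeps this seam inside an interval of $\mathbb Z_\ell$ over which no cover element has been played. When Spoiler plays over that interval, she first moves the seam into the longer remaining part, by swapping sheets over the positions it passes. She then answers by the bijection.

Finally, fix $r$ and let $g>2r+1$. By the girth and spacing conditions, every cycle of $H^g$ of length at most $2r+1$ uses only sites and hubs. So every 2-connected block of an $r$-ball lies within $2r+1$ consecutive circles and at most one hub. The ball therefore has treewidth $O(r)$.

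The maps from $A_H$ and $B_H$ to $H^g$ are at most $(2r+3)$-to-one on $r$-balls. So their $r$-balls have treewidth $O(r^2)$. Take one pair $A_H,B_H$ for each $g$. For each $r$ the bound applies to all but finitely many of them, so the class has locally bounded treewidth. No FO sentence is equivalent to $\varphi_\alpha$ on it. ∎

### 6.4 Part (b)

Fix $r$ and put $\ell=g=4r+3$. For large $N$, take $N$ points and $M=N\lceil\log N\rceil^2$ *special* circles, more than $g$ apart. Let $b=\lceil\log_2(M2^\ell)\rceil$. Link each site of each special circle to $b^2$ independent random points.

Fix a partition of the points into $2b$ nearly equal parts. Call a special circle *good* if each of its sites is linked to every part. This has probability at least $1-2b\ell e^{-b/4}\ge\frac12$. By Hoeffding's inequality, fewer than $M/4$ circles are good with probability at most $e^{-M/8}$. There are at most $N^N$ partitions. So with high probability every partition has at least $M/4$ good circles.

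The links form a bipartite multigraph between circles and points. Its expected number of cycles of length at most $g$ is at most $\sum_{j\le g}(M\ell^2b^4/N)^j$, which is polylogarithmic in $N$. From each such cycle choose a circle, delete its links, and stop calling it special. We obtain girth greater than $g$, while every partition still has a good circle.

Give each nonempty subset $S$ of each special circle its own code in $\{0,1\}^b$. For each $u\in S$ and each sequence $a_1,\dots,a_b$ of distinct points linked to $u$, add a *message* element $\mu$. Relations record:

- that $u$ owns $\mu$;
- that $a_i$ is a point of $\mu$, carrying the $i$-th bit of the code of $S$;
- the triples $(\mu,a_i,a_j)$ for $i<j$.

Say that $\mu$ *matches* $\mu'$ if
$$a_1<a_1'<a_2<a_2'<\dots<a_b<a_b'$$
and corresponding points carry the same bit. One FO formula expresses this for all $b$. It says that both recorded orders agree with $<$, that the two point sets strictly alternate starting with $\mu$, and that each point of $\mu$ has the same bit as the next point of $\mu'$. Matching messages have the same code.

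Let $\alpha(u;\mu)$ say that $\mu$ matches a message owned by $u$. Given an order, divide the points into $2b$ nearly equal intervals and take a good circle. For a nonempty subset $S$ of it, choose a message $\mu$ with the code of $S$ and with $a_i$ in interval $2i-1$. Each $u\in S$ owns a message with that code and with $a'_i$ in interval $2i$. No other site owns a message with that code. So $\mu$ defines $S$, and the frame $H$ is readable.

We claim that every cycle of $H^g$ of length at most $2r+1$ crosses the seam an even number of times. It is too short to use the added path. Replace each message on it by its owner. Replace each edge between two points by a path through a site linked to both. This gives a closed walk of length at most $4r+2$ that uses only links and cylinder edges, and has the same seam crossings.

Modulo 2, this walk is a sum of cycles of length at most $4r+2$. By the girth and spacing conditions, none of them uses a link. They lie in the cylinder and are shorter than $\ell$, so each crosses the seam an even number of times. This proves the claim.

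It follows that the twisted cover is trivial over every $r$-ball of $H^g$. For any element $x$, take the $r$-ball around its image. The parts of $A_H$ and $B_H$ over this ball are isomorphic by a map that preserves fibres and fixes everything outside the cover. After swapping all sheets if necessary, the map fixes $x$.

Thus the identity map from $A_H$ to $B_H$ preserves isomorphism types of $r$-neighbourhoods, yet $\varphi_\alpha$ distinguishes them. Since $\alpha$ does not depend on $r$, the sentence $\varphi_\alpha$ is not Hanf local. ∎
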